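\documentclass[letterpaper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\F{\mathcal{F}_a}
\def\dd{\mathrm{d}}
\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\A{\mathcal{A}}
\def\U{\mathcal{U}}
\def\CC{\mathcal{C}}
\def\Aut{\operatorname{Aut}}
\def\Cov{\operatorname{Cov}}
\def\Sym{\operatorname{Sym}}
\def\diam{\operatorname{diam}}
\def\dist{\operatorname{dist}}
\def\re{\operatorname{Re}}
\def\im{\operatorname{Im}}

\begin{document}

\title[Equidistribution in equal degrees]{Equidistribution for arbitrary holomorphic correspondences of equal degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

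\begin{abstract}
Let $F$ be a holomorphic correspondence on a compact Riemann surface such that $F$ and $F^{-1}$ have the same degree. We prove that iterated images and preimages under $F$ equidistribute if and only if no nonconstant continuous function semiconjugates $F$ to a rotation of the plane, and we list the correspondences for which such a function exists. The convergence holds for every initial measure that vanishes on polar sets, and, along a set of times of density one, for every initial point outside a polar set. No times have to be discarded if $F$ does not preserve the limit measure, is self-adjoint, or is a composition of two deleted covering correspondences. The last case contains the Bullett--Penrose family for every value of the parameter.
\end{abstract}
\maketitle

\section{Introduction}

The preimages of a nonexceptional point under a rational map of degree at least $2$ have a limit distribution that does not depend on the point. This was found by Brolin \cite{Bro65} for polynomials, and by Freire, Lopes and Ma\~n\'e \cite{FLM83} and Ljubich \cite{Lju83} in general. The same question makes sense for a holomorphic correspondence $F$ on a compact connected Riemann surface $X$. It is well understood when a point has more preimages than images, see \cite{Din05} and the introduction of \cite{DKW20}. We are concerned with the case in which the two numbers are equal to the same integer $d$. Such an $F$ is called \emph{balanced}.

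Equidistribution is known for several classes of balanced correspondences. Modular correspondences are treated in \cite{COU01,CO01,CU03}, and correspondences with a repeller in \cite{BS16}. Dinh, Kaufmann and Wu \cite{DKW20} proved that, if $F$ is not weakly modular, the normalized images of smooth measures converge, and so do those of points when no critical value is periodic. Matus de la Parra \cite{Mat24} then studied the weakly modular family of Bullett and Penrose \cite{BP94}, which in a suitable coordinate is
$$\F=J_a\circ\Cov_0^Q,\qquad Q(z)=z^3-3z,\qquad J_a(z)=\frac{(a+1)z-2a}{2z-(a+1)},\qquad a\neq1.$$
Here $\Cov_0^Q$ is the \emph{deleted covering correspondence}, whose graph is the curve $Q(z)=Q(w)$ with its diagonal component removed. By \cite{Mat24}, if $a$ lies in the Klein combination locus $\mathcal K$ of \cite{BL20}, then the images and preimages of all points but at most two equidistribute. Recently Kaufmann, Luo and Zhou \cite{KLZ26} worked under the weaker assumption that some iterate of $F$ is not weakly modular, and verified it for these matings.

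In this paper we remove the hypotheses on $F$ and determine exactly when equidistribution holds. There is an evident obstruction. We call $F$ \emph{rotational} if there are a nonconstant continuous function $u:X\to\C$ and a number $\lambda$ with $|\lambda|=1$ such that
\begin{equation}\label{eigen}
u(w)=\lambda u(z)\qquad\text{whenever }w\in F(z).
\end{equation}
Our first theorem says that this happens only for algebraic reasons.

\begin{theorem}\label{A}
A balanced correspondence $F$ is rotational if and only if it is of one of the following types, where $C$ is a compact Riemann surface and $\psi$ is a nonconstant holomorphic map.
\begin{itemize}
\item[(a)] There are $\psi:X\to C$ and an automorphism $A$ of $C$, other than a parabolic or loxodromic M\"obius map, such that $\psi(w)=A(\psi(z))$ on the graph of $F$.
\item[(b)] There is $\psi:X\to C$, with $C$ a torus, such that $\psi(w)-\psi(z)$ is a constant $t_i$ on each irreducible component of the graph, and some nontrivial continuous character of $C$ takes the same value at all the $t_i$.
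\item[(c)] There are a compact group $N\subset\Aut(C)$ of dimension one, a finite subgroup $K\subset N$ and $\psi:X\to C/K$, such that $\psi\times\psi$ sends each irreducible component of the graph onto the image in $C/K\times C/K$ of the graph of an element of $N$.
\end{itemize}
\end{theorem}

Our main theorem says that there is no other obstruction. We call a measure \emph{diffuse} if it vanishes on polar sets. We say that $F$ \emph{preserves} a measure if the pull-backs of this measure by the two projections of the normalized graph are equal. This is much stronger than invariance under $\frac1dF_*$.

\begin{theorem}\label{B}
Let $F$ be a balanced correspondence of degree $d$ that is not rotational. There are Borel probability measures $\mu_+$ and $\mu_-$ on $X$ with the following properties.
\begin{itemize}
\item[1.] For every diffuse probability measure $\theta$ and every continuous function $\varphi$,
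$$\int_X\Big|\Big\langle\frac1{d^n}(F^{\pm n})_*\delta_z-\mu_\pm,\varphi\Big\rangle\Big|\,\dd\theta(z)\to0\quad\text{as }n\to\infty.$$
In particular, $d^{-n}(F^{\pm n})_*\theta\to\mu_\pm$ weakly.
\item[2.] For every $z$ outside a polar set,
$$\frac1{d^n}(F^n)_*\delta_z\to\mu_+\quad\text{and}\quad\frac1{d^n}(F^{-n})_*\delta_z\to\mu_-$$
weakly, as $n\to\infty$ along a set of integers of density one, which may depend on $z$.
\item[3.] Each of $\mu_+$ and $\mu_-$ either is diffuse, or is carried by a polar set and preserved by $F$.
\end{itemize}
If $F$ is rotational, then no measures satisfy part $1$ or part $2$.
\end{theorem}

In the following cases the whole sequence converges. We give the statement for images; for preimages apply it to $F^{-1}$.

\begin{theorem}\label{C}
Let $F$ be as in Theorem \ref{B}, and suppose that one of the following holds:
\begin{itemize}
\item[1.] $F$ does not preserve $\mu_+$;
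\item[2.] $F=F^{-1}$;
\item[3.] $d\geq2$ and $F$ is a composition of two deleted covering correspondences.
\end{itemize}
Then $d^{-n}(F^n)_*\delta_z\to\mu_+$ as $n\to\infty$, for every $z$ outside a polar set. In case $1$, this holds at every point of any compact set $E$ with $F(E)\subset E$ that carries no preserved probability measure and contains no nonempty finite set $E'$ with $F(E')\subset E'$.
\end{theorem}

\begin{corollary}\label{D}
For every $a\in\C\setminus\{1\}$ there are probability measures $\mu_\pm$ such that $2^{-n}(\F^{\pm n})_*\delta_z\to\mu_\pm$ as $n\to\infty$, for every $z$ outside a polar set.
\end{corollary}

\subsection{Notes and references}

If $F$ preserves a probability measure, then all its iterates are weakly modular, and the results of \cite{DKW20,KLZ26,Luo24} do not apply. This is the case for every correspondence $P_1(z)=P_2(w)$ given by two polynomials of the same degree, since it preserves $\delta_\infty$. These have Lojasiewicz exponent $1$, so they are also outside the scope of \cite{Din05}. Another example is $\mathcal F_{-5}$ (Remark \ref{minus5}). Theorem \ref{B} uses no spectral gap, no trapping region and no assumption on critical orbits. For random walks on compact groups, the analogous criterion is due to Kawada and It\^o \cite{KI40}.

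We do not know whether the exceptional times in part $2$ of Theorem \ref{B} can always be removed, nor whether the exceptional set of points is always countable. We obtain no rate of convergence and do not study periodic points. For $a\in\mathcal K$, the result of \cite{Mat24} is more precise than Corollary \ref{D}, as it identifies the exceptional points and the supports of $\mu_\pm$.

Several ideas are borrowed. The action on square integrable $1$-forms and the identity (\ref{defect}) come from \cite{DKW20}, and Lemma \ref{split} is a form of Foguel's decomposition of a contraction \cite{Fog63}. The generic graph of a correspondence was studied by Krishnamoorthy \cite{Kri18}; see also \cite{Bel20}. The operator $S$ of Section \ref{equid} appears in \cite{KLZ26}. Lemma \ref{branches} is a weighted version of the branch counting in \cite{FLM83,Lju83}, and the way we use it is close to \cite{LS06}. The square function in the proof of Theorem \ref{C} is Stein's \cite{Ste61}.

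\subsection{Organization}

Section \ref{prelim} fixes the notation and isolates the part of the Sobolev space on which $F$ acts without loss of energy. In Section \ref{classification} we analyze this part and prove Theorem \ref{A}. In Section \ref{limits} we construct $\mu_\pm$. Theorems \ref{B} and \ref{C} and Corollary \ref{D} are proved in Section \ref{equid}.

\section{Preliminaries}\label{prelim}

\subsection{Holomorphic Correspondences}

Fix a smooth conformal metric on $X$ whose area form $\omega$ has mass one. Let $Y=\bigsqcup_iY_i$ be the disjoint union of the normalizations of the irreducible components of the graph of $F$, repeated according to multiplicity. The projections give holomorphic maps $p,q:Y\to X$ of degree $d$, nonconstant on each $Y_i$, and $F=q\circ p^{-1}$. Put
$$T=\frac1d\,p_*q^*\qquad\text{and}\qquad T^*=\frac1d\,q_*p^*.$$
These operators act on functions, forms and measures, with multiplicities. We have $T^*\theta=\frac1dF_*\theta$ and $\langle T^*\theta,\varphi\rangle=\langle\theta,T\varphi\rangle$. Both operators send continuous functions to continuous functions and do not increase the supremum norm. A measure $\sigma$ is \emph{stationary} if $T^*\sigma=\sigma$, and it is preserved if $p^*\sigma=q^*\sigma$. A \emph{word} is a composition of copies of $F$ and $F^{-1}$. A set $E$ is \emph{saturated} if $p^{-1}(E)=q^{-1}(E)$. Every polar set lies in a saturated polar set, and the same is true of sets of zero area.

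\begin{lemma}\label{constants}
Let $\sigma,\sigma'$ be nonzero finite positive measures with $q^*\sigma=p^*\sigma'$. Let $u,u'$ be real Borel functions such that $u\circ q-u'\circ p$ equals a constant $c_i$ almost everywhere on $Y_i$ for this measure. Then $c_i$ does not depend on $i$. If $\sigma=\sigma'$ and $u=u'$, then $c_i=0$.
\end{lemma}

\begin{proof}
Restrict $q^*\sigma$ to $Y_i$ and push it forward by $u\circ q$. After normalizing the masses, we find that $u_*\sigma$ is the translate of $u'_*\sigma'$ by $c_i$. No probability measure on $\R$ is invariant under a nonzero translation.
\end{proof}

\subsection{Sobolev Functions and Polar Sets}

Let $W=W^{1,2}(X,\R)$, and let $\mathcal H$ be the Hilbert space of real $1$-forms with $L^2$ coefficients. We write $\Delta=\dd{*}\dd$. The \emph{energy measure} $|\nabla u|^2\omega$ of $u\in W$ is conformally invariant. Pull-back and push-forward by nonconstant holomorphic maps between compact Riemann surfaces preserve $W$ and $\mathcal H$, are adjoint to each other on $\mathcal H$, and commute with $\dd$, $*$ and $\Delta$. We use the following standard facts, see \cite{AH96,Fug57,HKST15}.

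\begin{itemize}
\item[(S1)] Outside a polar set, every point is a Lebesgue point of a given $u\in W$, and we always give $u$ its Lebesgue value. A sequence that converges in $W$ has a subsequence that converges outside a polar set.
\item[(S2)] A finite signed measure that is continuous on smooth functions for the norm of $W$ is diffuse. If $\Delta v$ is a finite signed measure, the bounded truncations of $v$ belong to $W$. A Borel set that is null for all diffuse measures is polar.
\item[(S3)] For $f\geq0$ put $I_rf(x)=\int_{B(x,r)}f(y)\dist(x,y)^{-1}\omega(y)$, and let $If$ be the same integral over $X$. If $f\in L^2$, then $If$ is finite outside a polar set. If $u\in W$ is continuous, then for all $x$ and all small $r$,
$$|u(x)-u_{B(x,r)}|\leq c\,I_r|\nabla u|(x)\quad\text{and}\quad|u(x)-u_X|\leq c\,I|\nabla u|(x),$$
where $u_E$ is the mean of $u$ over $E$ and $c$ depends only on the metric.
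\item[(S4)] Given $u\in W$ and a polar set $E$, there is a Borel function $\rho\geq0$ in $L^2$ such that every rectifiable Jordan curve $\gamma$ with $\int_\gamma\rho<\infty$ avoids $E$, and $u$ is defined and continuous along $\gamma$.
\end{itemize}

\subsection{Chains}

Since $\|p^*\alpha\|^2=\|q^*\alpha\|^2=d\|\alpha\|^2$ for $\alpha\in\mathcal H$, expanding the square gives
\begin{equation}\label{defect}
\|\alpha\|^2-\|T\alpha\|^2=\frac1d\,\|q^*\alpha-p^*T\alpha\|^2.
\end{equation}
So $T$ is a contraction of $\mathcal H$. Its adjoint is $T^*$, which satisfies (\ref{defect}) with $p$ and $q$ exchanged.

\begin{definition}
A \emph{chain} is a sequence $(\alpha_n)_{n\in\Z}$ in $\mathcal H$, or in $W$, such that $q^*\alpha_n=p^*\alpha_{n+1}$ for all $n$. We denote by $\U\subset\mathcal H$ and by $\A\subset W$ the sets of forms and of functions that occur in a chain.
\end{definition}

In a chain, $\alpha_{n+1}=T\alpha_n$ and $\alpha_{n-1}=T^*\alpha_n$. Hence $\U$ and $\A$ are closed subspaces on which $T$ is invertible with inverse $T^*$. The Hodge star and the projections onto exact, coexact and harmonic forms commute with $p^*$ and $q^*$, so they preserve $\U$.

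\begin{lemma}\label{split}
If $u\in W$ and $\dd u\in\U$, then $u\in\A$. If $T^n\dd u\to0$ weakly for all $u\in\A$, then the same holds for all $u\in W$.
\end{lemma}

\begin{proof}
The chain through a nonzero form $\dd u$ consists of exact forms $\dd u_n$, and $u_n\circ q-u_{n+1}\circ p$ is constant on each $Y_i$. By Lemma \ref{constants} for the energy measures, the constant does not depend on $i$. We remove it by adding constants to the $u_n$, $n\neq0$.

By (\ref{defect}), $q^*T^n\alpha-p^*T^{n+1}\alpha\to0$ for every $\alpha\in\mathcal H$. A diagonal argument then shows that every weak limit point of $T^n\alpha$ lies in $\U$. As $\U^\perp$ is $T$-invariant, $T^n\to0$ weakly on $\U^\perp$. Finally, the orthogonal projection onto $\U$ commutes with the Hodge projections, so it sends exact forms to exact forms.
\end{proof}

\section{Classification of Rotational Correspondences}\label{classification}

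Theorem \ref{A} will follow from the next proposition, which is also the starting point for Theorem \ref{B}.

\begin{proposition}\label{dichotomy}
If $F$ is not of type \textup{(a)}, \textup{(b)} or \textup{(c)}, then $T^n\dd u\to0$ weakly in $\mathcal H$ for every $u\in W$.
\end{proposition}

\subsection{First Integrals}

A \emph{first integral} is a nonconstant $u\in W$ with $u\circ p=u\circ q$. It need not be continuous, so its level curves require some care.

\begin{lemma}\label{curves}
Suppose that $F$ has a first integral. Then there is a nonempty countable family $\mathcal J$ of pairwise disjoint oriented Jordan curves, of finite total length and avoiding the critical values of $p$ and $q$, such that
\begin{itemize}
\item[1.] the oriented curves that are components of some $p^{-1}(\gamma)$, $\gamma\in\mathcal J$, are the same as those that are components of some $q^{-1}(\gamma)$, $\gamma\in\mathcal J$;
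\item[2.] $F$ preserves a finite measure $\phi$ equivalent to arc length on $\bigcup\mathcal J$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $u$ be a first integral, and let $E$ be a saturated polar set containing the critical values and the non-Lebesgue points of $u$. The sets $L_t=\{x\notin E:u(x)=t\}$ are saturated and pairwise disjoint.

For almost every $t$, the set $\{u>t\}$ has finite perimeter. Its boundary current is then the sum of a countable family $\mathcal J_t$ of oriented rectifiable Jordan curves, whose lengths add up to the perimeter \cite[4.2.25]{Fed69}. We have $u=t$ at each Lebesgue point of $u$ on the reduced boundary, and so almost everywhere on these curves. For $\rho$ as in (S4), the coarea formula gives
$$\int_\R\sum_{\gamma\in\mathcal J_t}\Big(\int_\gamma\rho\Big)\dd t=\int_X\rho\,|\nabla u|\,\omega<\infty.$$
Thus, for almost every $t$, all the curves of $\mathcal J_t$ lie in $L_t$.

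A surface contains no uncountable family of disjoint triods, that is, of homeomorphic copies of the letter Y \cite{Moo28}. So, except for countably many $t$, the set $L_t$ contains no triod, and every Jordan curve in $L_t$ is a path component of $L_t$. In particular the curves of $\mathcal J_t$ are disjoint.

Let $\phi_t$ be arc length on $\bigcup\mathcal J_t$ multiplied by $|\nabla u|$. By the coarea formula, $\int\chi(t)\phi_t\,\dd t=\chi(u)|\nabla u|^2\omega$ for bounded Borel $\chi$, and the right hand side is preserved by $F$. Hence $\phi_t$ is finite and preserved for almost every $t$. By the same formula, it is equivalent to arc length for almost every $t$.

Fix $t$ with all these properties and with $0<\omega(\{u>t\})<1$. Let $\tilde\gamma$ be a component of $p^{-1}(\gamma)$, with $\gamma\in\mathcal J_t$. Then $q(\tilde\gamma)$ is a path connected subset of $L_t$ of positive $\phi_t$-measure, so it lies in some $\gamma'\in\mathcal J_t$. The Jordan curve $\tilde\gamma$ is therefore a component of $q^{-1}(\gamma')$. The orientations agree, since both are induced by $\{u\circ p>t\}$. The argument is symmetric in $p$ and $q$.
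\end{proof}

We call $\ell(\gamma)=\phi(\gamma)$ the \emph{flux} of $\gamma\in\mathcal J$. The fluxes are positive and summable. We make $\mathcal J$ into a locally finite graph by regarding each curve $\tilde\gamma$ in part $1$ as an edge between $\gamma=p(\tilde\gamma)$ and $\gamma'=q(\tilde\gamma)$. Then
\begin{equation}\label{flux}
\deg(p|_{\tilde\gamma})\,\ell(\gamma)=\deg(q|_{\tilde\gamma})\,\ell(\gamma').
\end{equation}

\begin{lemma}\label{finite}
Every connected component $\CC$ of the graph $\mathcal J$ is finite.
\end{lemma}

\begin{proof}
Suppose that $\CC$ is infinite. In this proof a \emph{disc} in $X$ is a Jordan domain of diameter less than $\varepsilon$ bounded by a curve of $\CC$, where $\varepsilon$ is small and fixed. All but finitely many curves of $\CC$ bound a disc. The components of the preimages of a disc by $p$ and $q$ are Jordan domains of small diameter, and a curve bounds at most one such domain. So an edge between the boundaries of two discs $B$ and $B'$ bounds a domain $\tilde B\subset Y$ that is mapped properly onto $B$ and $B'$ by the two projections. In this way a path of such edges gives a diagram of proper maps
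$$B_0\leftarrow\tilde B_1\to B_1\leftarrow\cdots\leftarrow\tilde B_r\to B_r,$$
which we call a \emph{corridor} from $B_0$ to $B_r$. Given a disc $B_0'\Subset B_0$, we can choose a component of its preimage in $\tilde B_1$, map it to $B_1$, and so on. This produces a corridor that starts at $B_0'$ and is compactly contained in the first one.

\emph{Step 1: a sequence of concentric curves.} The curves that bound discs span a subgraph of $\CC$ with an infinite connected component. On it $\ell$ takes infinitely many values. By (\ref{flux}), an edge can change $\ell$ only if one of its two discs contains a critical value. Hence two of the discs contain the same point, and we get discs $D_1\Subset D_0$ joined by a corridor $\mathsf K_0$ from $D_0$ to $D_1$. Inductively, inside $\mathsf K_{j-1}$ there is a corridor $\mathsf K_j$ from $D_j$ to a disc $D_{j+1}\Subset D_j$. As the total length is finite, each domain of $\mathsf K_j$ shrinks to a point when $j\to\infty$, which we call its center. Let $\xi$ be the center of $D_0$. After dropping the first corridors, we may assume that the arrows of $\mathsf K_0$ have no critical points other than the centers. So each arrow is a cyclic covering, possibly of degree one, branched only at the center.

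Suppose that a disc $B\Subset D_0$ does not contain $\xi$. A corridor inside $\mathsf K_0$ starting at $B$ consists of homeomorphisms, and ends at a disc in $D_1$ that does not contain $\xi$. Continuing with $\mathsf K_1,\mathsf K_2,\dots$, we find a curve of flux $\ell(\partial B)$ in every $D_j$. This contradicts summability. Therefore the curves of $\CC$ in $D_0$ all surround $\xi$, and they form a nested sequence $\gamma_1,\gamma_2,\dots$ shrinking to $\xi$.

The corridor $\mathsf K_0$ carries each $\gamma_j$ to another curve of this sequence. By (\ref{flux}) it multiplies the flux by a number $\kappa$ that depends only on the degrees of the arrows, and $\kappa<1$ because $\ell(\partial D_j)\to0$. Let $V$ be the open annulus between $\gamma_j$ and $\gamma_{j+1}$. We will show that $\ell(\gamma_j)=\ell(\gamma_{j+1})$ for all $j$, which again contradicts summability.

\emph{Step 2: $V$ lies on the left of both its boundary curves, or on the right of both.} The cycle $\Sigma=\sum_{\gamma\in\CC}\gamma$ satisfies $p^*\Sigma=q^*\Sigma$. So its class in $H^1(X,\R)$ is represented by $\re\eta$, with $\eta$ a holomorphic form such that $p^*\eta=q^*\eta$. Pull-back multiplies $1+\operatorname{ord}\eta$ by the local degree. If $\eta\neq0$, following this quantity along the centers of $\mathsf K_0$ gives $\kappa=1$. Hence $\eta=0$, and $\Sigma$ is the boundary of a function $k$ of bounded variation. The difference $k\circ q-k\circ p$ is a constant $c_i$ on each $Y_i$.

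Each $\gamma_j$ has a neighborhood that meets no other curve of $\CC$. This property passes along edges, so it holds for all $\gamma\in\CC$. Thus $k$ equals a constant $k^+(\gamma)$ immediately to the left of $\gamma$, and $k^+(\gamma)-1$ immediately to the right. Lemma \ref{constants}, applied to $k^+$ and to the restriction of $\phi$ to $\bigcup\CC$, gives $c_i=0$. So $k^+$ is constant on $\CC$. Since $k$ is constant on $V$, the claim follows.

\emph{Step 3: $\phi$ is uniform on each boundary curve of $V$.} Write $\overline V=\mathbb S/\Z$ with $\mathbb S=\{0\leq\im\zeta\leq b\}$, conformally in the interior, and lift $\phi$ to $\partial\mathbb S$. The corridor $\mathsf K_0$ carries $\overline V$ to another closed annulus around $\xi$, through unramified coverings that respect $\phi$. All the annuli involved have $\mathbb S$ as universal covering, with the same lifted measure. Their covering groups are cyclic and commensurable, so they consist of translations, and the last one is $\kappa\Z$. Repeating, we see that the lifted measure is invariant under translation by $\kappa^n$ for every $n\geq0$. Hence it is a multiple of length on each boundary line.

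\emph{Step 4: conclusion.} Join $\gamma_j$ to $\gamma_{j+1}$ by a path in $\CC$. The normalized fiber product of copies of $Y$ along this path has a component $\tilde Y$, with projections $\tilde p,\tilde q$ to $X$, containing a Jordan curve $\tilde\gamma$ that covers $\gamma_j$ by $\tilde p$ and $\gamma_{j+1}$ by $\tilde q$. These coverings respect orientation and $\phi$. The closure $E$ of $\bigcup\CC$ is saturated, so $\tilde p^{-1}(E)=\tilde q^{-1}(E)$, and $V$ is a component of $X\setminus E$. By Step 2, one component $\tilde V$ of $\tilde Y\setminus\tilde p^{-1}(E)$ adjacent to $\tilde\gamma$ is mapped onto $V$ by both $\tilde p$ and $\tilde q$.

Let the real axis correspond to $\gamma_j$. Near a point of $\tilde\gamma$, on the side of $\tilde V$, consider the holomorphic functions
$$\ell(\gamma_j)\,\zeta\circ\tilde p\qquad\text{and}\qquad\ell(\gamma_{j+1})\,(ib-\zeta)\circ\tilde q.$$
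They extend continuously to an arc of $\tilde\gamma$. By Step 3, both are real there and parametrize the arc by the measure $\tilde p^*\phi$, in the same direction. By Schwarz reflection they differ by a real constant. Their imaginary parts are harmonic on all of $\tilde V$, so they coincide on $\tilde V$. Taking suprema gives $\ell(\gamma_j)\,b=\ell(\gamma_{j+1})\,b$.
\end{proof}

We will use Trofimov's theorem \cite{Tro85}, see also \cite[Theorem 2.1]{TT21}: the vertices of a connected, locally finite, vertex-transitive graph of polynomial growth can be partitioned into finite blocks, permuted by all automorphisms, so that the induced permutation group of the set of blocks has finite stabilizers.

\begin{proposition}\label{integral}
If $F$ has a first integral, then it is of type \textup{(a)} or \textup{(c)}.
\end{proposition}

\begin{proof}
Take a component $\CC$ as in Lemma \ref{finite}, and use $\phi$ to identify each $\gamma\in\CC$ with $\R/\ell(\gamma)\Z$. In these coordinates, all images and preimages of a point are obtained by adding a number from a fixed finite set. So the number of points reached from $x\in\gamma$ by words of length at most $n$ is bounded by a polynomial in $n$. Let $R_n\subset X\times X$ be the reduced union of the graphs of these words. As $\gamma$ is infinite, the degree of $R_n$ over the first factor has the same bound.

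Let $\Omega$ be an algebraic closure of $\C(X)$. Form a graph on the nonconstant points of $X(\Omega)$ by joining $p(y)$ to $q(y)$ for each nonconstant $y\in Y(\Omega)$. The group $\Aut(\Omega/\C)$ acts on it, transitively on vertices. Let $\mathcal G$ be the component of the tautological point $x_0$, and let $G$ be the stabilizer of $\mathcal G$. The cardinality of a ball of radius $n$ in $\mathcal G$ is the degree of $R_n$, so Trofimov's theorem applies.

Regard each block $B$ as an $\Omega$-point of a symmetric power of $X$, and let $L_B\subset\Omega$ be its field of definition. An automorphism of $\Omega$ over $\C$ fixes $L_B$ pointwise if and only if it maps $B$ to itself, and then it belongs to $G$. For the block $B_0$ of $x_0$ this gives $L_{B_0}\subset\C(X)$, and hence a map $\psi:X\to X'$ with $\C(X')=L_{B_0}$. The fiber of $\psi$ through $x_0$ is an orbit of $\Aut(\Omega/L_{B_0})$, so it lies in $B_0$. Therefore the curve $\psi(x)=\psi(x')$ is contained in some $R_n$.

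The compositum $L$ of all the $L_B$ is stable under $G$, and $\Aut(\Omega/L_{B_0})$ acts on it through a finite group $K$. So $L$ is the function field of a compact Riemann surface $C$, with $X'=C/K$. Let $\pi:C\to X'$ be the projection and $c_0\in C(\Omega)$ the tautological point. For each $i$, choose $y\in Y_i(\Omega)$ with $p(y)=x_0$, and $g\in G$ with $q(y)=gx_0$. Since $g$ preserves $L$, we have $gc_0=g_i(c_0)$ for some $g_i\in\Aut(C)$. Then $(\psi p(y),\psi q(y))=(\pi c_0,\pi g_i(c_0))$, so the image of $Y_i$ in $X'\times X'$ is that of the graph of $g_i$.

A first integral $u$ is constant on almost every fiber of $\psi$, so $u=u'\circ\psi$. The Sobolev function $u'\circ\pi$ is invariant under $K$ and the $g_i$, and hence under the closure $N$ of the group they generate. The group $N$ is compact. This is automatic unless $C$ is the sphere, and then it holds because $N$ preserves a nonzero finite measure without atoms, the energy measure of $u'\circ\pi$. A compact subgroup of $\Aut(C)$ of dimension at least two is transitive, so $\dim N\leq1$. If $N$ is finite, $F$ is of type (a) with $A$ the identity of $C/N$. Otherwise it is of type (c).
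\end{proof}

\subsection{Chains of Functions}

We distinguish three cases, according to the size of $\U$ and $\A$.

\begin{lemma}\label{harmonic}
If $\U$ contains a nonzero harmonic form and $\A$ contains a nonconstant function, then $F$ is of type \textup{(a)}, \textup{(b)} or \textup{(c)}.
\end{lemma}

\begin{proof}
The holomorphic forms in the complexification of $\U$ make up a nonzero finite dimensional space on which $T$ is unitary. If $\eta_0$ is an eigenvector, then $F$ preserves $\sigma=i\eta_0\wedge\overline{\eta_0}$. On the space $\{u\in\A:\int u\,\sigma=0\}$ with the norm $\|\dd u\|$, the operator $T$ is unitary and preserves the nonzero compact quadratic form $\int u^2\sigma$. So it has a finite dimensional invariant subspace. We obtain a nonconstant complex Sobolev function $u$ with $u\circ q=\lambda\,u\circ p$ and $|\lambda|=1$.

By Proposition \ref{integral} we may assume that there is no first integral. Then $|u|$ is constant, say $|u|=1$. The real form $\beta=\bar u\,\dd u/(2\pi i)$ is closed and $p^*\beta=q^*\beta$. Its exact part satisfies the same equation, so it vanishes by Lemma \ref{constants}. Thus $\beta=\re\eta$ for a nonzero holomorphic form with $p^*\eta=q^*\eta$.

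If there is a second, independent form with this property, the quotient of the two is a meromorphic function showing that $F$ is of type (a). Otherwise, $\re\eta$ and $\im\eta$ span the kernel of $p^*-q^*$ in $H^1(X,\R)$. This kernel is defined over $\mathbb Q$, so the periods of $\eta$ form a lattice $\Lambda$. For $\psi=\int\eta:X\to\C/\Lambda$, the difference $\psi\circ q-\psi\circ p$ is a constant $t_i$ on $Y_i$. Since $u$ is a constant multiple of $e^{2\pi i\re\psi}$, the function $e^{2\pi i\re\zeta}$ is a character of $\C/\Lambda$, and it takes the value $\lambda$ at every $t_i$. So $F$ is of type (b).
\end{proof}

\begin{lemma}\label{ranktwo}
Suppose that $\dd u\wedge\dd v\neq0$ for some $u,v\in\A$. Then $F$ is of type \textup{(a)}, or $T^n\dd w\to0$ weakly for all $w\in\A$.
\end{lemma}

\begin{proof}
Let $R$ be the union of the graphs of the words with as many letters $F$ as letters $F^{-1}$. It is an equivalence relation and a countable union of curves. Each function in $\A$ is constant on the classes of $R$ outside a saturated null set. After removing such a set, we may also assume that $E=\{\dd u\wedge\dd v\neq0\}$ is a union of classes and that the area formula holds on $E$ for $\Psi=(u,v)$:
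$$\int_{\R^2}\#\big(E\cap\Psi^{-1}(\xi)\big)\,\dd\xi=\int_E|\dd u\wedge\dd v|\in(0,\infty).$$
So uncountably many classes are finite. Two distinct irreducible curves meet in a finite set, and therefore $R$ consists of finitely many curves.

Sending a generic point to its class defines a holomorphic map from $X$ to some $\Sym^mX$. Normalizing its image, we get $\psi:X\to C$ whose generic fibers are the classes. If $z_1\in F(z)$ and $z_1'\in F(z')$, then $z$ and $z'$ are equivalent if and only if $z_1$ and $z_1'$ are. Hence $\psi\circ q=A\circ\psi\circ p$ for an automorphism $A$ of $C$. Every $w\in\A$ has the form $w'\circ\psi$, and $T^nw=w'\circ A^n\circ\psi$. If $F$ is not of type (a), then $A$ is parabolic or loxodromic. In that case $(A^n)^*\alpha\to0$ weakly for forms $\alpha$ supported away from the fixed points, and by density for all $L^2$ forms.
\end{proof}

In the remaining case the quotient of $X$ by the functions in $\A$ behaves like a tree. The proof constructs its half-trees.

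\begin{lemma}\label{rankone}
Suppose that $\U$ contains no nonzero harmonic form and that $\dd u\wedge\dd v=0$ for all $u,v\in\A$. Then $F$ has a first integral, or $T^n\dd u\to0$ weakly for all $u\in\A$.
\end{lemma}

\begin{proof}
Let $\mathcal D$ be a countable dense $\mathbb Q$-subspace of $\A$ with $T\mathcal D=\mathcal D$. Put
$$Z=\R^{\mathcal D},\qquad\Phi=(u)_{u\in\mathcal D}:X\to Z,\qquad m=\Phi_*\omega,$$
and define $\tau:Z\to Z$ by $(\tau\zeta)_u=\zeta_{Tu}$. Then $\Phi\circ q=\tau\circ\Phi\circ p$ almost everywhere, so the bijection $\tau$ preserves the class of $m$. Every $w\in\A$ can be viewed as an element of $L^2(Z,m)$, and then $Tw=w\circ\tau$.

\emph{Step 1: an integral kernel.} Let $u\in\mathcal D$ and let $f$ be a bounded Borel function on $Z$. The form $f(\Phi)\dd u$ lies in $\U$, and its image by $T$ is $f(\tau\Phi)\dd(Tu)$. It is closed: this follows from the hypothesis if $f$ is a smooth compactly supported function of finitely many coordinates, and in general by approximation. Its harmonic part lies in $\U$, so it vanishes. By Lemma \ref{split}, $f(\Phi)\dd u$ is the differential of a function in $\A$.

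Disintegrate $\omega=\int\omega_\zeta\,\dd m(\zeta)$ over $\Phi$, and consider the currents
$$\beta\mapsto\int\frac{\dd u\wedge\beta}{\omega}\,\dd\omega_\zeta.$$
Their masses $M_u(\zeta)=\int|\nabla u|\,\dd\omega_\zeta$ define a function in $L^2(m)$, and their integral against $f\,\dd m$ is the exact form $f(\Phi)\dd u$. Testing on a countable dense set of smooth closed forms, we see that almost all these currents are exact. So they equal $\dd k^u_\zeta$, where $k^u_\zeta$ has bounded variation and mean zero, and $\|k^u_\zeta\|_{L^2}\leq cM_u(\zeta)$ by the Sobolev inequality. We have
\begin{equation}\label{kernel}
\dd\int f(\zeta)\,k^u_\zeta\,\dd m(\zeta)=f(\Phi)\,\dd u\qquad\text{whenever }fM_u\in L^1(m).
\end{equation}
For bounded $f$ the integral lies in $\A\subset L^2(Z,m)$. Hence $k^u_\zeta\in L^2(Z,m)$ for almost every $\zeta$, and $k^u_\zeta(\zeta')$ is a kernel in $L^2(m\times m)$.

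\emph{Step 2: half-trees.} Let $u,v\in\mathcal D$, and put $a=\int fk^u_\zeta\,\dd m$ and $b=\int gk^v_\zeta\,\dd m$ with $f,g$ bounded. Then $\dd(ab)=bf\,\dd u+ag\,\dd v$. By (\ref{kernel}), the function
$$\iint f(\zeta)g(\zeta')\Big[k^u_\zeta k^v_{\zeta'}-k^v_{\zeta'}(\zeta)\,k^u_\zeta-k^u_\zeta(\zeta')\,k^v_{\zeta'}\Big]\dd m(\zeta)\,\dd m(\zeta')$$
is constant. As $f$ and $g$ are arbitrary, the bracket is constant for almost every $(\zeta,\zeta')$. So $k=k^u_\zeta$ and $k'=k^v_{\zeta'}$ satisfy $(k-s)(k'-s')=s''$ for some real numbers $s,s',s''$.

Suppose that $k$ and $k'$ are nonzero. Since $\dd u$ vanishes almost everywhere on each level set of $u$, the point $\zeta$ is not an atom of $m$, and we may assume $\zeta\neq\zeta'$. Then $\dd k$ and $\dd k'$ are carried by different fibers of $\Phi$. If $s''\neq0$, choose a Lipschitz function $\chi$ with compact support in $\R\setminus\{s\}$ such that $\chi(k)$ is not constant. Then $\chi(k)$ is also a Lipschitz function of $k'$. Its differential is absolutely continuous with respect to both $|\dd k|$ and $|\dd k'|$, which is impossible. Therefore, for almost every $(\zeta,\zeta')$,
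\begin{equation}\label{nocross}
(k-s)(k'-s')=0\quad\text{for some }s,s'\in\R.
\end{equation}

Condition (\ref{nocross}) is closed in $L^2\times L^2$. Indeed, along a convergent sequence of pairs we can pass to the limit if $s$ and $s'$ stay bounded, and otherwise one of the two limit functions is constant. So (\ref{nocross}) holds on the product of the essential ranges of $\zeta\mapsto k^u_\zeta$ and $\zeta\mapsto k^v_\zeta$. After discarding a $\tau$-invariant null set, it holds for all $u,v\in\mathcal D$ and all $\zeta,\zeta'$, including $\zeta=\zeta'$.

In particular, each $k^u_\zeta$ takes at most two values. This also applies to $k^{u+rv}_\zeta=k^u_\zeta+rk^v_\zeta$ for $r\in\mathbb Q$. So, for a given $\zeta$, all the nonzero $k^u_\zeta$ define the same partition of $Z$ into two sets of positive measure, modulo null sets. We call these sets the \emph{sides} of $\zeta$. They are defined on the set $Z_1$ where some $k^u_\zeta$ is nonzero, and every $\dd u$ vanishes almost everywhere outside $\Phi^{-1}(Z_1)$. By (\ref{nocross}), for any $\zeta,\zeta'\in Z_1$, some side of $\zeta$ is disjoint from some side of $\zeta'$.

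Computing $Ta=a\circ\tau$ by (\ref{kernel}), we get, modulo constants,
$$\int f(\tau\zeta)\,k^{Tu}_\zeta\,\dd m(\zeta)=\int f(\zeta)\,k^u_\zeta\circ\tau\,\dd m(\zeta),$$
where both integrals converge in $L^2$ of the measure $\min(m,\tau^{-1}_*m)$. A change of variable shows that $k^{Tu}_\zeta$ is a positive multiple of $k^u_{\tau\zeta}\circ\tau$ plus a constant. Hence $Z_1$ is invariant, and $\tau$ sends the sides of $\zeta$ to those of $\tau\zeta$.

\emph{Step 3: recurrence.} We apply the Hopf decomposition \cite{Kre85} to $\tau$ on $Z_1$. Suppose first that $Z_1$ is a disjoint union $\bigsqcup_{j\in\Z}\tau^jB$. For $u\in\mathcal D$ and fixed $j$, the forms $T^n(1_{\tau^jB}(\Phi)\,\dd u)$ are pairwise orthogonal, so they tend weakly to $0$. Summing over $j$ and using density, $T^n\dd u\to0$ weakly for all $u\in\A$.

Otherwise $\tau$ is conservative on an invariant set $Z_2\subset Z_1$ of positive measure. Consider the pairs $(\zeta,h)$, where $\zeta\in Z_2$ and $h$ is a side of $\zeta$. The map $(\zeta,h)\mapsto(\tau\zeta,\tau h)$ is a two-point extension of $\tau$, so it is conservative, and so are its powers. Since the measure algebra of $m$ is separable, for almost every pair there is $n\geq1$ with
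$$m(\tau^nh\,\triangle\,h)<\min\{m(h),1-m(h)\}.$$
Then $\tau^nh$ meets $h$, and their complements meet. By Step 2, one of $h$ and $\tau^nh$ contains the other. The set of pairs with $\tau^nh\subsetneq h$ is invariant, and on it $m(h)$ strictly decreases under the $n$-th power. By recurrence this set is null, and the same holds for the opposite inclusion.

We conclude that there are $n\geq1$, $u\in\mathcal D$ and a set $B$ of positive measure such that $k^u_\zeta\neq0$ and $k^u_\zeta\circ\tau^n=k^u_\zeta$ for $\zeta\in B$. The function $w=\int_Bk^u_\zeta\,\dd m\in\A$ satisfies $T^nw=w$, and it is not constant by (\ref{kernel}). For every Lipschitz $\chi$, the sum $\sum_{j<n}\chi(T^jw)$ has equal pull-backs by $p$ and $q$. If all these sums were constant, $w$ would take finitely many values, which a nonconstant function in $W$ cannot do. So one of them is a first integral.
\end{proof}

\begin{proof}[Proof of Proposition \ref{dichotomy}]
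By Lemma \ref{split} it suffices to consider $u\in\A$, and we may assume that $\A$ contains a nonconstant function. By Lemma \ref{harmonic}, $\U$ contains no nonzero harmonic form, and by Proposition \ref{integral} there is no first integral. Now Lemma \ref{ranktwo} or Lemma \ref{rankone} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
In type (a), $A$ lies in a compact abelian subgroup of $\Aut(C)$. The continuous eigenfunctions of this group span a dense subspace of the continuous functions on $C$, so one of them is not constant. In type (b) take the character, and in type (c) take a nonconstant continuous $N$-invariant function. Composing with $\psi$, we obtain (\ref{eigen}).

If $F$ is of none of these types, Proposition \ref{dichotomy} and Rellich's theorem give $T^n\varphi-\int T^n\varphi\,\omega\to0$ in $L^2$ for smooth $\varphi$. By uniform approximation this holds for continuous $\varphi$. A solution of (\ref{eigen}) has $T^nu=\lambda^nu$, so it must be constant.
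\end{proof}

\section{The Limit Measures}\label{limits}

From now on $F$ is not rotational. Put $\theta_n=T^{*n}\omega$ and, for a continuous real function $\varphi$,
\begin{equation}\label{un}
u_n=T^n\varphi-\langle\theta_n,\varphi\rangle.
\end{equation}
We first show that the initial measure is forgotten, and then that $\theta_n$ converges.

\begin{lemma}\label{memory}
For every diffuse probability measure $\theta$, we have $u_n\to0$ in $L^1(\theta)$. In particular $T^{*n}\theta-\theta_n\to0$ weakly.
\end{lemma}

\begin{proof}
We may assume that $\varphi$ is smooth. By Theorem \ref{A} and Proposition \ref{dichotomy}, $u_n\to0$ weakly in $W$ and strongly in $L^2$. So $|u_n|\to0$ weakly in $W$. Suppose that $\int|u_n|\,\dd\theta\geq\varepsilon>0$ along a subsequence. By Mazur's lemma and (S1), some convex combinations of these $|u_n|$ tend to $0$ outside a polar set. They are uniformly bounded, and dominated convergence gives a contradiction.
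\end{proof}

\begin{lemma}\label{bounded}
If $\mu$ is a limit point of $(\theta_n)$, then $\mu$ is stationary and the signed measure $p^*\mu-q^*\mu$ is diffuse.
\end{lemma}

\begin{proof}
Lemma \ref{memory} for $\theta=\theta_1$ gives $\theta_{n+1}-\theta_n\to0$, so $\mu$ is stationary. The density of $\theta_1$ is in $L^r$ for some $r>1$. Hence $\theta_1-\omega=\Delta g$ with $g\in W$ continuous. For $v_n=\sum_{j<n}T^{*j}g$ we have
$$\Delta v_n=\theta_n-\omega,\qquad T^*v_n=v_{n+1}-g,\qquad v_n-T^*v_n=g-T^{*n}g.$$
The signed measure $\Delta(v_n+T^*v_n)$ has total variation at most $4$. Therefore
$$\|\dd v_n\|^2-\|T^*\dd v_n\|^2=-\int(v_n-T^*v_n)\,\Delta(v_n+T^*v_n)\leq8\|g\|_\infty.$$
By (\ref{defect}) for $T^*$, the forms $\dd(v_n\circ p-v_{n+1}\circ q)$ are bounded in $L^2$, although the $\dd v_n$ need not be. Since
$$p^*\theta_n-q^*\theta_{n+1}=\Delta(v_n\circ p-v_{n+1}\circ q)+p^*\omega-q^*\omega,$$
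these measures are bounded in the dual of $W^{1,2}(Y)$. So $p^*\mu-q^*\mu$ belongs to this dual, and (S2) applies.
\end{proof}

\begin{proposition}\label{mu}
The sequence $\theta_n$ converges to a probability measure $\mu_+$. This measure either is diffuse, or is carried by a polar set and preserved by $F$.
\end{proposition}

\begin{proof}
A finite measure is, in a unique way, the sum of a diffuse part and a part carried by a polar set, and $T^*$ respects this decomposition. If a limit point of $(\theta_n)$ has a nonzero diffuse part, the normalization $\theta$ of this part is stationary. Then $\theta_n\to\theta$ by Lemma \ref{memory}.

Otherwise every limit point is carried by a polar set, and so it is preserved, by Lemma \ref{bounded}. Suppose that there are two limit points. Normalizing the positive and negative parts of their difference, we get mutually singular preserved probability measures $\alpha$ and $\beta$. Let $v\in L^1$ solve $\Delta v=\alpha-\beta$. Then $v\circ q-v\circ p$ is harmonic, so it is a constant $c_i$ on $Y_i$. For $t\in\R$ put
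$$\sigma_t=\beta+\Delta\max(v,t).$$
Locally $v=s_1-s_2$ with $\Delta s_1=\alpha$ and $\Delta s_2=\beta$, and $\sigma_t=\Delta\max(s_1,s_2+t)$. So $\sigma_t$ is a probability measure. It tends to $\alpha$ as $t\to-\infty$ and to $\beta$ as $t\to+\infty$. By (S2), $\sigma_t-\sigma_0$ is diffuse. Thus the polar part of $\sigma_0$ is dominated by every $\sigma_t$, and hence by both $\alpha$ and $\beta$. It follows that $\sigma_0$ is diffuse.

On $Y_i$ we have $p^*\sigma_t=q^*\sigma_{t+c_i}$. Writing $d_i$ for the degree of $q$ on $Y_i$, we get $T^*\sigma_t=\sum_i\frac{d_i}d\,\sigma_{t+c_i}$. Hence $T^{*n}\sigma_0$ is the expectation of $\sigma_{t_n}$, where $t_n$ is the random walk on $\R$ that takes the step $c_i$ with probability $d_i/d$. This sequence is constant if all the $c_i$ vanish. If the mean step is nonzero, it tends to $\alpha$ or to $\beta$. In the remaining case it tends to $(\alpha+\beta)/2$, by the central limit theorem. So $\theta_n$ converges by Lemma \ref{memory}, a contradiction.
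\end{proof}

\section{Equidistribution of $\{F^n\}_n$}\label{equid}

To pass from measures to points we use Akcoglu's theorem \cite{Akc75}: if $S$ is a positive linear contraction of $L^2$ and $0\leq f\in L^2$, then $\sup_N\frac1N\sum_{n<N}S^nf$ belongs to $L^2$.

\begin{proof}[Proof of Theorem \ref{B}]
Condition (\ref{eigen}) is symmetric in $F$ and $F^{-1}$, so it is enough to treat images. Parts $1$ and $3$ follow from Lemma \ref{memory} and Proposition \ref{mu}.

For part $2$, let $g_1,\dots,g_d$ be the local branches of $F$ at a generic point $x$, and put
$$Sf(x)=\frac1d\sum_{j=1}^d|g_j'(x)|\,f(g_j(x)),$$
where the derivatives are measured in the fixed metric. By the Cauchy--Schwarz inequality, $(Sf)^2\omega\leq T(f^2\omega)$. So $S$ is a positive contraction of $L^2(\omega)$, and
$$M=\sup_N\frac1N\sum_{n<N}S^n1$$
belongs to $L^2$. By (S3), $\mathcal E=\{IM=\infty\}$ is polar.

Let $\varphi$ be smooth with $|\nabla\varphi|\leq1$, and let $u_n$ be as in (\ref{un}). Then $|\nabla u_n|\leq S^n1$, and (S3) gives
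$$\frac1N\sum_{n<N}|u_n(z)|\leq\frac1N\sum_{n<N}\big|(u_n)_{B(z,r)}\big|+c\,I_rM(z).$$
For fixed $r$ the first term on the right tends to $0$, by Lemma \ref{memory}. For $z\notin\mathcal E$ the second tends to $0$ with $r$. Hence
\begin{equation}\label{cesaro}
\frac1N\sum_{n<N}|u_n(z)|\to0\qquad\text{for all }z\notin\mathcal E.
\end{equation}
Metrize weak convergence by countably many smooth test functions. By (\ref{cesaro}) and Proposition \ref{mu}, the distance from $T^{*n}\delta_z$ to $\mu_+$ tends to $0$ in Ces\`aro mean, and so along a set of density one.

Finally, let $u$ satisfy (\ref{eigen}). Part $1$ or part $2$ would make $\lambda^nu$ tend to a constant, in $L^1(\omega)$ or at almost every point along a set of density one. In both cases $u$ is constant if $\lambda=1$, and comparing consecutive times gives $u=0$ if $\lambda\neq1$.
\end{proof}

A \emph{random path} from $x=x_0$ is obtained by choosing $y_j$ uniformly in $p^{-1}(x_{j-1})$, with multiplicity, and putting $x_j=q(y_j)$. Then $T^n\varphi(x)$ is the expectation of $\varphi(x_n)$. For a function $f$ on $Y$, write $f_n=f(y_1)+\dots+f(y_n)$. Let $B$ be the set of critical values of $p$, and let $B_\infty$ be the countable set $\bigcup_{n\geq0}F^{-n}(B)$.

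\begin{lemma}\label{branches}
Let $f$ be a continuous function on $Y$ with $q_*e^f\leq d$, let $h>0$ and let $x\notin B_\infty$. If $\liminf f_n/n>4h$ for almost every path from $x$, then the sequence $T^n\varphi$ is equicontinuous at $x$, for every continuous $\varphi$.
\end{lemma}

\begin{proof}
The operator $T_f\nu=\frac1dp_*(e^fq^*\nu)$ does not increase the mass of positive measures. Put $\omega'=\omega+\sum_{b\in B}\delta_b$. Then
$$\nu=\sum_{n\geq0}e^{-hn}\,T_f^n\omega'$$
is a finite measure with no atom at $x$.

Fix $\varepsilon>0$. Choose $L$ such that, with probability at least $1-\varepsilon$, we have $f_n\geq4hn-L$ for all $n$. Choose $\delta>0$ such that $\varphi$ oscillates by at most $\varepsilon$ on sets of diameter at most $\delta$, and $f$ oscillates by at most $h$ on each connected set whose image by $p$ has diameter at most $\delta$. In a chart centered at $x$, let $D_n$ be the disc of radius $r+r/(n+1)$, where $r$ will be chosen small.

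Call a path $(y_1,\dots,y_n)$ \emph{good} if $f_j\geq4hj-L$ for $j\leq n$, and there are holomorphic maps $s_j:D_n\to Y$ with $s_j(x)=y_j$ such that, writing $g_0=\mathrm{id}$ and $g_j=q\circ s_j$,
$$p\circ s_j=g_{j-1}\quad\text{and}\quad\diam g_{j-1}(D_n)\leq\delta\qquad\text{for }1\leq j\leq n.$$
The empty path is good. Since $x\notin B_\infty$, each path of length $n$ has probability $d^{-n}$, and different good paths give different branches $g_n$ of $F^n$, counted with multiplicity. For a good path, $\sum_jf\circ s_j\geq3hn-L$ on $D_n$. Hence
$$d^{-n}\sum_{\text{good}}\int_{D_n}g_n^*\omega'\leq e^{L-3hn}\,T_f^n\omega'(D_0)\leq e^{L-2hn}\nu(D_0).$$
So, for $0<\eta<1$, the good paths with $\int_{D_n}g_n^*\omega'>\eta e^{-hn}$ have total probability at most $\eta^{-1}e^{L-hn}\nu(D_0)$.

For any other good path, $g_n(D_n)$ avoids $B$ and has area at most $\eta e^{-hn}$, counted with multiplicity. A holomorphic map $g$ from a disc of radius $\rho$ to $X$ whose area $a$ is below a fixed threshold satisfies $|g'(0)|^2\leq ca/\rho^2$ \cite[Lemma 4.3.1]{MS12}. Thus
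$$\diam g_n(D_{n+1})\leq c'(n+2)^2\big(\eta e^{-hn}\big)^{1/2}\leq\delta,$$
if $\eta$ is small enough, independently of $n$ and $r$. Since $g_n$ lifts through $p$, every continuation of the path with $f_{n+1}\geq4h(n+1)-L$ is good.

Now choose $r$ so that $\eta^{-1}e^L\nu(D_0)\sum_ne^{-hn}\leq\varepsilon$. With probability at least $1-2\varepsilon$, all initial segments of the path are good. Therefore $|T^n\varphi(x')-T^n\varphi(x)|\leq\varepsilon+4\varepsilon\|\varphi\|_\infty$ for all $n$ and all $x'$ in the disc of radius $r$.
\end{proof}

\begin{lemma}\label{weight}
Let $\mathcal S$ be a compact convex set of stationary probability measures, none of which is preserved. There is a continuous function $f$ on $Y$ with $q_*e^f=d$ and $\min_{\mu\in\mathcal S}\langle\mu,p_*f\rangle>0$.
\end{lemma}

\begin{proof}
By the Hahn--Banach theorem there is a continuous $\chi$ on $Y$ with $\langle p^*\mu-q^*\mu,\chi\rangle\geq1$ for all $\mu\in\mathcal S$. For small $s>0$ put $f=s\chi-q^*\log\big(\frac1dq_*e^{s\chi}\big)$. Then $q_*e^f=d$, and by stationarity
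$$\langle p^*\mu,f\rangle=s\langle p^*\mu,\chi\rangle-d\Big\langle\mu,\log\Big(\frac1dq_*e^{s\chi}\Big)\Big\rangle=s\langle p^*\mu-q^*\mu,\chi\rangle+O(s^2),$$
uniformly in $\mu\in\mathcal S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
It suffices to prove the convergence for a fixed smooth test function $\varphi$.

\emph{Case 1.} Put $v=\limsup_n|T^n\varphi-\langle\mu_+,\varphi\rangle|$. This is a bounded Borel function with $v\leq Tv$. For $\varepsilon>0$ let $U$ be the interior of $\{v\leq\varepsilon\}$. By part $1$ of Theorem \ref{B}, $U$ contains every point at which $T^n\varphi$ is equicontinuous. We will also use that, for continuous $f$ and any starting point,
\begin{equation}\label{mart}
\frac{f_n}n-\frac1n\sum_{j<n}\frac1d\,p_*f(x_j)\to0\quad\text{almost surely},
\end{equation}
by the law of large numbers for martingales with bounded increments.

The measure $\mu_+$ is diffuse by Proposition \ref{mu}. By Lemma \ref{memory} it is the only diffuse stationary probability measure, so it is extremal among stationary measures, and hence ergodic. Take $f$ from Lemma \ref{weight} with $\mathcal S=\{\mu_+\}$. By Birkhoff's theorem and (\ref{mart}), Lemma \ref{branches} applies at $\mu_+$-almost every point, so $\mu_+(U)=1$. If $\theta$ is a diffuse probability measure, then $T^{*n}\theta(U)\to1$, and
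$$\int v\,\dd\theta\leq\limsup_n\int v\,\dd(T^{*n}\theta)\leq\varepsilon.$$
As $\varepsilon$ and $\theta$ are arbitrary, $\{v>0\}$ is polar by (S2).

Now let $E$ be as in the statement, and apply Lemma \ref{weight} to the set $\mathcal S$ of all stationary probability measures on $E$. For every starting point in $E$, almost surely all limit points of $\frac1n\sum_{j<n}\delta_{x_j}$ lie in $\mathcal S$ \cite{Bre60}. By (\ref{mart}) and Lemma \ref{branches}, $E\setminus B_\infty\subset U$. The closure of the forward orbit of any $z\in E$ is forward invariant, so it contains a minimal nonempty compact forward invariant set $E_0$. This set is infinite, and its set of accumulation points is again forward invariant. So $E_0$ is perfect, hence uncountable, and it meets $U$. Thus every point of $E$ reaches $U$ with positive probability. By compactness the time and the probability can be taken uniform, so almost every path from $z$ enters $U$. Stopping the bounded submartingale $v(x_n)$ at the first entrance gives $v(z)\leq\varepsilon$.

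\emph{Cases 2 and 3.} We claim that, for all $\alpha\in\mathcal H$,
\begin{equation}\label{square}
\sum_{n\geq1}n\,\|T^{n+2}\alpha-T^n\alpha\|^2\leq c\,\|\alpha\|^2.
\end{equation}
For a self-adjoint contraction this follows from the spectral theorem, because $\sum_nn\lambda^{2n}(1-\lambda^2)^2\leq1$ on $[-1,1]$. This settles the claim in case $2$.

The deleted covering correspondence of a map $R$ of degree $k$ has normalized action $(k\Pi-1)/(k-1)$ on $\mathcal H$, where $\Pi=\frac1kR^*R_*$ is an orthogonal projection. In case $3$, $T$ is a product of two such operators, and $d=(k_1-1)(k_2-1)$. By the two subspaces theorem \cite{Hal69}, $\mathcal H$ is the orthogonal sum of a part on which the two projections commute, and of a direct integral of planes on which both have rank one. On the first part $T$ is self-adjoint. On each plane it is a real matrix of norm at most $1$ and determinant $1/d\leq1/2$. If its spectral radius is at most $9/10$, its $n$-th power has norm at most $(n+1)(9/10)^{n-1}$. Otherwise its eigenvalues are real, the smaller has modulus at most $5/9$, and the two spectral projections are uniformly bounded. So (\ref{square}) holds on each plane with a uniform constant, and the claim follows.

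By (\ref{square}) for $\alpha=\dd\varphi$, the function $H=\big(\sum_nn|\nabla(u_{n+2}-u_n)|^2\big)^{1/2}$ belongs to $L^2$. The $u_n$ have mean zero, so (S3) and Minkowski's inequality give
$$\Big(\sum_nn\,|u_{n+2}(z)-u_n(z)|^2\Big)^{1/2}\leq c\,IH(z)<\infty$$
outside a polar set. At such a point, the Cauchy--Schwarz inequality gives $\max_{j\leq n}|u_{n+2j}(z)-u_n(z)|\to0$. If also $z\notin\mathcal E$, then (\ref{cesaro}) yields $u_n(z)\to0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{D}]
The involution $J_a$ is the deleted covering correspondence of a map of degree $2$. So $\F$ and $\F^{-1}$ are as in case $3$ of Theorem \ref{C}, and it remains to check that they are not rotational.

In each of the types (a), (b) and (c), the automorphisms of $C$ involved preserve a smooth area form. Pulling it back by $\psi$, after pushing it to $C/K$ in type (c), we get a finite preserved measure that is positive on nonempty open sets. On the other hand, $J_a$ and one branch of $\Cov_0^Q$ fix the point $1$ with derivative $-1$. Their composition is a branch of $\F$ with multiplier $1$. It is not the identity, since the graph of $\F$ is irreducible of degree $2$. A small disc in an attracting petal has pairwise disjoint images under the iterates of this branch, and a preserved measure gives them all the same mass. So no such measure exists.
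\end{proof}

\begin{remark}\label{minus5}
The map $J_{-5}$ fixes $1$ and exchanges $-2$ and $\infty$. The measure
$$2\delta_1+\delta_{-2}+\delta_\infty=Q^*\Big(\delta_{-2}+\frac13\delta_\infty\Big)$$
is therefore preserved by both $J_{-5}$ and $\Cov_0^Q$. So every iterate of $\mathcal F_{-5}$ is weakly modular, and Corollary \ref{D} cannot be obtained by applying \cite{DKW20} to an iterate.
\end{remark}

\end{document}
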